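\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\hyp}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf Constructions of $H$-tori and the Hopf problem in $\hyp^2\times\R$ and $\E(\kappa,\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{Keywords: constant mean curvature, Hopf problem, Wente tori, Alexandrov Theorem, homogeneous 3-manifolds, finite type.}}

\begin{abstract}
We prove that $\hyp^2\times\R$ contains infinitely many immersed tori of constant mean curvature $H$ for every $H>\frac12$. The range is sharp, and the Alexandrov Theorem in this space therefore fails without embeddedness. More generally, we determine the exact set of values $H$ for which a homogeneous space $\E(\kappa,\tau)$ contains an $H$-torus. In the Heisenberg space, every $H\neq0$ occurs. We also prove that all $H$-tori in these spaces, apart from those made of fibres, come from an explicit family of commuting ordinary differential equations. Thus the theorems of Wente and of Pinkall and Sterling hold in $\E(\kappa,\tau)$.
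\end{abstract}

\section*{Introduction}

M. F. Elbert and R. Sa Earp \cite{ESE} proved that a compact embedded hypersurface of $\hyp^n\times\R$ with constant $r$-mean curvature $H_r>0$ is a rotational sphere, and that these spheres exist exactly when $H_r>\frac{n-r}{n}$. For $r=1$ this goes back to W.-T. Hsiang and W.-Y. Hsiang \cite{HH}. The {\it Hopf problem} asks whether the conclusion survives when the hypersurface is only immersed.

For $r\geq2$ the equation forces partial convexity, which leads to rigidity. See \cite{EGR} for $r=n=2$, \cite{LMS} for strictly convex hypersurfaces, and the recent filling theorems of J. You and H. Zhang \cite{YZ} and of H. Alencar and M. Batista \cite{AB}. None of this applies to general surfaces of constant mean curvature $H$, which we call $H$-surfaces.

For these, the natural setting is the family of homogeneous spaces $\E(\kappa,\tau)$. It includes $\hyp^2\times\R$, the Heisenberg space ${\rm Nil}_3$ and $\widetilde{\rm PSL}_2(\R)$ (see the survey \cite{FM}). U. Abresch and H. Rosenberg \cite{AR1,AR2} proved that immersed $H$-spheres in $\E(\kappa,\tau)$ are rotational. When $\kappa>0$ there are rotational $H$-tori (see \cite{T}), and $\mathbb S^2\times\R$ contains further tori of Delaunay type, whose analogues in $\hyp^2\times\R$ are not compact \cite{MT}. In $\R^3$, H. Wente \cite{W} solved the Hopf problem by constructing immersed $H$-tori. In $\hyp^2\times\R$, ${\rm Nil}_3$ and $\widetilde{\rm PSL}_2(\R)$ we know of no earlier closed $H$-surface of positive genus.

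Our main result, Theorem \ref{main}, solves the Hopf problem in these three spaces for every value of $H$:

\medskip
{\it $\E(\kappa,\tau)$ contains an immersed $H$-torus if and only if $4H^2+\kappa>0$ and $(H,\tau)\neq(0,0)$. In that case it contains infinitely many.}
\medskip

In Theorem \ref{finite} we prove that every $H$-torus which is not made of fibres is of finite type. This means that it is obtained by integrating two explicit commuting polynomial vector fields on a finite-dimensional space. In $\R^3$ this is the theorem of U. Pinkall and I. Sterling \cite{PS}; see \cite{Bo} for the other space forms.

The proofs use several known ideas. Our spectral parameter is the phase in B. Daniel's family of sister surfaces \cite{D}. Polynomial Killing fields, and the use of ellipticity to find them, come from \cite{PS} and \cite{BFPP}. Spinor representations in these spaces go back to \cite{BT}. Integrable structures were found earlier in ${\rm Nil}_3$ \cite{Be,DIK} and for minimal surfaces in $\mathbb S^2\times\R$ \cite{HKS}. The limit in which we close the periods corresponds to the large solutions used by Wente.

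Two points make the construction work for all $H$. First, the inequality $4H^2+\kappa>0$ makes the orbits of our vector fields bounded. Second, the periods can be computed along curves that shrink to a point, so the limit period problem is the same in all the spaces. The rest of the surface stays regular because of a conservation law, and needs no estimates.

Section 2 gives the equations of an $H$-surface, and Section 3 the vector fields. The tori are constructed in Section 4, and Section 5 treats an arbitrary $H$-torus. Our method is confined to genus one, and leaves the following open.

\medskip
{\bf Question:} Does $\hyp^2\times\R$ contain closed $H$-surfaces of every genus, for every $H>\frac12$?

\section{Preliminaries}

Let $M^2(\kappa)$ be the complete simply connected surface of curvature $\kappa$, with area form $dA$. The space $\E=\E(\kappa,\tau)$ is the simply connected homogeneous 3-manifold with a Riemannian submersion $\pi:\E\to M^2(\kappa)$ whose fibres are the orbits of a unit Killing field $\xi$, and such that the 1-form $\eta$ dual to $\xi$ satisfies $d\eta=-2\tau\,\pi^*dA$ (see \cite{D}). Thus $\E(-1,0)=\hyp^2\times\R$. For $\tau\ne0$ we obtain ${\rm Nil}_3$ if $\kappa=0$, $\widetilde{\rm PSL}_2(\R)$ if $\kappa<0$, and the Berger spheres if $\kappa>0$.

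The group $G$ of isometries preserving $\xi$ and the orientation acts simply transitively on the unit horizontal vectors of $\E$. We identify $G$ with this circle bundle. Let $\Theta$ (complex) and $\Omega$ (real) be the pullbacks to $G$ of the coframe and of the connection form of the unit tangent bundle of $M^2(\kappa)$. Then $(\Theta,\Omega,\eta)$ is the Maurer--Cartan form of $G$, the metric of $\E$ is $|\Theta|^2+\eta^2$, and
\begin{equation}\label{str}
d\Theta=i\,\Omega\wedge\Theta,\qquad d\Omega=\tfrac{i\kappa}{2}\,\Theta\wedge\bar\Theta,\qquad d\eta=-i\tau\,\Theta\wedge\bar\Theta .
\end{equation}
Forms on $\C$ that satisfy (\ref{str}) are induced by a map $F:\C\to G$, unique up to left translation. We call $F$ a {\it frame} of its projection $X:\C\to\E$. Rotating the frame through an angle $\psi$ replaces $(\Theta,\Omega,\eta)$ by $(e^{-i\psi}\Theta,\Omega-d\psi,\eta)$.

We write the elements of the Lie algebra $\mathfrak g$ as triples $(b,a,h)\in\C\times\R\times\R$, according to the values of $\Theta,\Omega,\eta$. The element $\xi=(0,0,1)$ is central. The quotient $\mathfrak h(\kappa)=\mathfrak g/\R\xi$ is the algebra of Killing fields of $M^2(\kappa)$. It has the bracket
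$$[(b,a),(b',a')]=\bigl(i(a'b-ab'),\,-\tfrac{i\kappa}{2}(b\bar b'-\bar bb')\bigr)$$
and the invariant quadratic form $a^2+\kappa|b|^2$. We call $R\in\mathfrak g$ a {\it unit rotation} if it generates, with period $2\pi$, the rotations that fix a fibre pointwise.

\begin{lem}\label{rot}
{\rm i)} If $a^2+\kappa|b|^2>0$, then $Y_*=(b,a,h)$ has the form $\theta R_*+h'\xi$, with $R_*$ a unit rotation and $\theta\neq0$.

{\rm ii)} Let $Y_*$ have this form. For $Y$ near $Y_*$ there is a unit rotation $R(Y)$, smooth in $Y$, such that $R(Y)$ and $\xi$ span the centralizer of $Y$. It equals $R_*$ when $Y$ lies in the span of $R_*$ and $\xi$.
\end{lem}

\noindent{\bf Proof}: The inequality says that the Killing field induced on $M^2(\kappa)$ is an infinitesimal rotation about a point. This gives i). That point is a nondegenerate zero, so it persists and depends smoothly on $Y$. Let $R(Y)$ be the unit rotation about the fibre over it. A Killing field that commutes with $Y$ preserves this zero, and so is a combination of $R(Y)$ and $\xi$. \qed

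\medskip
Let $X$ be an immersion with unit normal $N$ and mean curvature function $H_X$. Write $\xi=T+\nu N$, with $T$ tangent. Since $\xi$ is a Killing field,
\begin{equation}\label{div}
\operatorname{div}T=2H_X\,\nu .
\end{equation}

\begin{lem}\label{nec}
If $\E$ contains a closed immersed $H$-surface, then $4H^2+\kappa>0$. If $H=\tau=0$, the surface is a slice of $\mathbb S^2\times\R$.
\end{lem}

\noindent{\bf Proof}: If $H=\tau=0$, the height function is harmonic, hence constant. Thus we may suppose $\kappa\le0$. The smallest cylinder about a given fibre that encloses the surface touches it. This cylinder lies over a circle, so twice its mean curvature is greater than $\sqrt{-\kappa}$. Comparison at the contact point gives $2|H|>\sqrt{-\kappa}$. \qed

\medskip
From now on we suppose that $4H^2+\kappa>0$ and $(H,\tau)\ne(0,0)$. After scaling the metric we have $H^2+\tau^2=1$. We set
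\begin{equation}\label{const}
\mu_0=H+i\tau,\qquad k=4H^2+\kappa-2>-2,\qquad \kappa_\mu=k-\mu^2-\mu^{-2}\quad(|\mu|=1).
\end{equation}
Then $\kappa_{\mu_0}=\kappa$, and $\kappa_\mu>0$ for $\mu$ near $i$.

\section{Mean curvature for conformal immersions}

We write $z=x+iy$, $\partial=\partial/\partial z$ and $\bar\partial=\partial/\partial\bar z$. Given $s=(s_1,s_2):\C\to\C^2$, let
$$\varphi=s_1s_2,\qquad \varrho=|s_1|^2+|s_2|^2,\qquad D=|s_1|^4-|s_2|^4 .$$
For $|\mu|=1$ we consider the forms
\begin{equation}\label{forms}
\begin{aligned}
\Theta_\mu&=\mu s_1^2\,dz-\mu^{-1}\bar s_2^2\,d\bar z,\\
\Omega_\mu&=i(\mu^2-\tfrac k2)\varphi\,dz-i(\mu^{-2}-\tfrac k2)\bar\varphi\,d\bar z,\\
\eta_\mu&=\mu\varphi\,dz+\mu^{-1}\bar\varphi\,d\bar z.
\end{aligned}
\end{equation}
They satisfy $|\Theta_\mu|^2+\eta_\mu^2=\varrho^2|dz|^2$ and $\Theta_\mu\wedge\bar\Theta_\mu=D\,dz\wedge d\bar z$. The basic equations are
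\begin{equation}\label{dirac}
\partial\bar s_1=-\tfrac14\bigl(k|s_1|^2+2|s_2|^2\bigr)s_2,\qquad
\partial\bar s_2=\tfrac14\bigl(2|s_1|^2+k|s_2|^2\bigr)s_1 .
\end{equation}
For an arbitrary $s$, let $r_1,r_2$ be the left sides of (\ref{dirac}) minus the right sides. Substitution gives
\begin{equation}\label{res}
\begin{aligned}
\partial\bar\varphi-\tfrac12D&=\bar s_2r_1+\bar s_1r_2,\\
d\Theta_\mu-i\,\Omega_\mu\wedge\Theta_\mu&=-2\bigl(\mu s_1\bar r_1+\mu^{-1}\bar s_2r_2\bigr)\,dz\wedge d\bar z .
\end{aligned}
\end{equation}
Moreover, whenever $\partial\bar\varphi=\frac12D$, we have
\begin{equation}\label{res2}
d\Omega_\mu=\tfrac i2\kappa_\mu D\,dz\wedge d\bar z,\qquad d\eta_\mu=-i(\im\mu)D\,dz\wedge d\bar z .
\end{equation}
Hence (\ref{dirac}) implies that $\mathcal A_\mu=(\Theta_\mu,\Omega_\mu)$ satisfies the Maurer--Cartan equation of $\mathfrak h(\kappa_\mu)$, for every $\mu$.

\begin{prop}\label{rep}
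Let $s:\C\to\C^2\setminus\{0\}$ be a real analytic solution of {\rm(\ref{dirac})} with $D\not\equiv0$. Then the forms {\rm(\ref{forms})}, at $\mu=\mu_0$, define a real analytic conformal immersion $X:\C\to\E$. It has constant mean curvature $H$, metric $\varrho^2|dz|^2$ and angle function
$$\nu=\bigl(|s_1|^2-|s_2|^2\bigr)/\varrho .$$
Conversely, every conformal $H$-immersion of $\C$ with $\nu\not\equiv0$ arises in this way, after replacing $z$ by $\bar z$ if necessary. If $X$ has a period $\omega$, then $s(z+\omega)=(\chi s_1(z),\bar\chi s_2(z))$ for a constant $\chi$ with $|\chi|=1$.
\end{prop}

\noindent{\bf Proof}: By (\ref{res}) and (\ref{res2}) the equations (\ref{str}) hold, so $X$ exists and has the stated metric. The pullback of $\pi^*dA$ is $D\,dx\wedge dy$. Thus $\nu=D/\varrho^2$ for one choice of the normal. Also,
\begin{equation}\label{div2}
\varrho^2\operatorname{div}T=4\re\partial(\bar\mu_0\bar\varphi)=2HD .
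\end{equation}
By (\ref{div}), $H_X=H$ wherever $\nu\ne0$. This set is dense by analyticity.

Conversely, take an $H$-immersion and any frame for it. Conformality says that $(\Theta(\partial),\bar\Theta(\partial),\eta(\partial))=\mu_0(s_1^2,-s_2^2,s_1s_2)$ for a smooth nowhere zero $s$. Orient $\C$ so that $\nu=D/\varrho^2$. The equation for $d\eta$ gives the imaginary part of $\partial(\bar\mu_0\bar\varphi)$, and (\ref{div}) gives its real part. Together they yield $\partial\bar\varphi=\frac12D$.

By (\ref{str}) and (\ref{res2}), the form $\Omega-\Omega_{\mu_0}$ is closed. Rotating the frame does not change $\varphi$, so we can arrange $\Omega=\Omega_{\mu_0}$. Now (\ref{res}) gives
$$|s_2||r_1|=|s_1||r_2|,\qquad |s_1||r_1|=|s_2||r_2|.$$
Hence $r_1=r_2=0$ wherever $\nu\neq0$. This set is dense because $H$-surfaces are analytic. Finally, the frame with $\Omega=\Omega_{\mu_0}$ is unique up to a constant rotation, which proves the last assertion. \qed

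\section{Examples of $H$-surfaces of finite type}

Fix an integer $d\geq2$. Let $\mathcal P_d$ be the real vector space of all $s\in\C^2$ together with the intermediate coefficients of two Laurent polynomials
\begin{equation}\label{poly}
\begin{aligned}
b&=\mu^ds_1^2+\mu^{d-2}b_{d-2}+\dots+\mu^{2-d}b_{2-d}-\mu^{-d}\bar s_2^2,\\
a&=i\mu^{d+1}\varphi+\mu^{d-1}a_{d-1}+\dots+\mu^{1-d}a_{1-d}-i\mu^{-d-1}\bar\varphi .
\end{aligned}
\end{equation}
The exponents go down in steps of two, and $a_{-j}=\bar a_j$. For $|\mu|=1$ we regard $K=(b,a)$ as an element of $\mathfrak h(\kappa_\mu)$. Written out, and with $Z$ in place of $\partial$, the Lax equation $dK=[K,\mathcal A_\mu]$ is
\begin{equation}\label{lax}
\begin{aligned}
Zb&=-(\mu^2-\tfrac k2)\varphi\,b-i\mu s_1^2\,a,\\
Z\bar b&=(\mu^2-\tfrac k2)\varphi\,\bar b-i\mu s_2^2\,a,\\
Za&=\tfrac i2\kappa_\mu\,\mu\,(s_2^2b+s_1^2\bar b).
\end{aligned}
\end{equation}
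We set
\begin{equation}\label{BQ}
B=s_2^2b_{d-2}+s_1^2\bar b_{2-d},\qquad Q=s_2^2b_{d-2}-s_1^2\bar b_{2-d}-k\varphi^2+2ia_{d-1}\varphi .
\end{equation}

\begin{prop}\label{flow}
There is a unique complex polynomial vector field $Z$ on $\mathcal P_d$ that satisfies {\rm(\ref{lax})} for all $\mu$. It has the following properties.
\begin{itemize}
\item[i)] The equations {\rm(\ref{dirac})} hold with $Z$ in place of $\partial$. Moreover, $Z\varphi=-\frac12B$, $Z\bar\varphi=\frac12D$ and $Q=2(s_1Zs_2-s_2Zs_1)$.
\item[ii)] The real vector fields $Z_1=Z+\bar Z$ and $Z_2=i(Z-\bar Z)$ commute and are complete.
\item[iii)] $Q$ is a first integral.
\end{itemize}
\end{prop}

\noindent{\bf Proof}: We compare coefficients. In the first two equations of (\ref{lax}) the terms in $\mu^{d+2}$ cancel. The terms in $\mu^{-d}$ give (\ref{dirac}), and the terms in $\mu^d$ give
$$
\begin{aligned}
Zs_1&=-\tfrac12s_2b_{d-2}+\bigl(\tfrac k4\varphi-\tfrac i2a_{d-1}\bigr)s_1,\\
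Zs_2&=-\tfrac12s_1\bar b_{2-d}-\bigl(\tfrac k4\varphi-\tfrac i2a_{d-1}\bigr)s_2 .
\end{aligned}
$$
This implies i). The remaining terms define $Zb_j$ and $Z\bar b_j$. Next,
$$s_2^2b+s_1^2\bar b=\mu^{d-2}B+\dots+\mu^{-d}D.$$
So the right side of the third equation has extreme terms $-\frac i2\mu^{d+1}B$ and $-\frac i2\mu^{-d-1}D$. They agree with the values of $Z\varphi$ and $Z\bar\varphi$ already found, and the other terms define $Za_j$.

Let $\mathcal A_1,\mathcal A_2$ be the coefficients of $dx,dy$ in $\mathcal A_\mu$, as functions on $\mathcal P_d$. Then $Z_jK=[K,\mathcal A_j]$. The algebraic computation (\ref{res}), (\ref{res2}) and i) give $Z_1\mathcal A_2-Z_2\mathcal A_1+[\mathcal A_1,\mathcal A_2]=0$. By the Jacobi identity,
$$[Z_1,Z_2]K=\bigl[K,\;Z_1\mathcal A_2-Z_2\mathcal A_1+[\mathcal A_1,\mathcal A_2]\bigr]=0$$
for every $\mu$. Thus the real polynomial field $[Z_1,Z_2]$ annihilates $s_1^2$, $s_2^2$ and all the $a_j,b_j$, and so it vanishes.

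The quadratic form $a^2+\kappa_\mu|b|^2$ is a first integral for each $\mu$. Its coefficient of $\mu^{2d}$ is $Q$, which proves iii). On an arc about $\mu=i$ we have $\kappa_\mu>0$, so there the values $a(\mu)$ and $b(\mu)$ are bounded along each orbit. Finitely many of these values determine all the coefficients linearly. Hence the orbits are bounded and the fields are complete. \qed

\medskip
Each point of $\mathcal P_d$ therefore determines a real analytic {\it orbit} $\C\to\mathcal P_d$, along which $Z$ acts as $\partial$. If $Q\neq0$, then $s$ never vanishes on the orbit, by (\ref{BQ}). If also $D\not\equiv0$, Proposition \ref{rep} gives an $H$-immersion of the whole plane, without branch points. We say that these immersions are of {\it finite type}.

\section{Examples of $H$-tori in $\E(\kappa,\tau)$}

In this section $d=2$, and we write $w=b_0$ and $p=a_1$. The third equation in (\ref{lax}) gives $Zp=\frac i2(kB-D)$ and $Z\bar p=\frac i2(kD-B)$. It follows that
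$$C=p+ik\varphi+i\bar\varphi$$
is a first integral. We put $\Gamma=-2\re C$. On the set $\varphi\neq0$, where $|\nu|<1$, we define real functions $u,v$ and complex functions $S_\pm$ by
$$v+iu=\frac{\varrho\,w}{s_1\bar s_2},\qquad S_\pm=\frac Q\varphi+(k\pm2)\varphi .$$

\begin{lem}\label{reduced}
On the set $\varphi\ne0$ we have $u=\Gamma+\im\bigl(Q/\varphi-(k-2)\varphi\bigr)$ and
\begin{equation}\label{red}
\begin{aligned}
Z\varphi&=-\tfrac12\varphi\,(v-i\nu u),&\qquad Z\bar\varphi&=\frac{2\nu|\varphi|^2}{1-\nu^2},\\
Z\nu&=-\tfrac14(S_+-\nu^2S_-),& Zv&=\tfrac i4uS_+-\tfrac14\nu vS_-+\frac{\varphi\bar S_+}{1-\nu^2}.
\end{aligned}
\end{equation}
Moreover, over this set the associated immersion has a frame $\hat F$ with
\begin{equation}\label{hat}
\begin{aligned}
\hat\Theta&=\frac{(1+\nu)\mu_0\varphi\,dz-(1-\nu)\bar\mu_0\bar\varphi\,d\bar z}{\sqrt{1-\nu^2}},\qquad \hat\eta=2\re(\mu_0\varphi\,dz),\\
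\hat\Omega&=2\re\Bigl[\Bigl(i\mu_0^2\varphi+\frac{i\varphi}{1-\nu^2}-\frac i4S_+\Bigr)dz\Bigr].
\end{aligned}
\end{equation}
\end{lem}

\noindent{\bf Proof}: From the definitions,
$$s_2^2w=\tfrac{1-\nu}2\varphi(v+iu),\qquad s_1^2\bar w=\tfrac{1+\nu}2\varphi(v-iu),\qquad (1-\nu^2)\varrho^2=4|\varphi|^2.$$
Thus $B=\varphi(v-i\nu u)$ and $D=4\nu|\varphi|^2/(1-\nu^2)$, which give the first line of (\ref{red}). Also, (\ref{BQ}) becomes
\begin{equation}\label{Qrel}
Q/\varphi=-\nu v+iu+2iC+k\varphi+2\bar\varphi .
\end{equation}
Its imaginary part is the formula for $u$. By Proposition \ref{flow} i),
\begin{equation}\label{logs}
Z\log\frac{s_1}{s_2}=-\frac{Q}{2\varphi},\qquad
Z\log\frac{\bar s_1}{\bar s_2}=-\frac\varphi2\Bigl(k-2+\frac4{1-\nu^2}\Bigr).
\end{equation}
Since $|s_1/s_2|^2=(1+\nu)/(1-\nu)$, the sum of these two equations gives $Z\nu$.

The real part of (\ref{Qrel}) says that $\nu v+\re\bigl(Q/\varphi-(k+2)\varphi\bigr)$ is a first integral. Hence
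$$Z(\nu v)=-\tfrac14S_+(v-i\nu u)+\frac{\nu\varphi\bar S_+}{1-\nu^2}.$$
Subtracting $vZ\nu$ and dividing by $\nu$ we obtain $Zv$, first where $\nu\ne0$ and then by continuity.

To get (\ref{hat}), rotate the frame through $\psi=\arg(s_1/s_2)$. The difference of the equations (\ref{logs}) is $2iZ\psi$. \qed

\medskip
We next solve the limit period problem. Let $\omega=(\omega_1,\omega_2)\in\C^2$, with $\im(\omega_2/\omega_1)>0$. Let $\wp$ be the Weierstrass function of the lattice generated by $\omega_1$ and $\omega_2$, and set
$$e=\wp(\omega_2/2),\qquad P(z)=\wp(z+\omega_1/2)-e,\qquad c_j(\omega)=\int_0^{\omega_j}P\,dz .$$
Since $P$ has no residues, $c_j$ does not depend on the path.

\begin{lem}\label{period}
For every real line $\Lambda_0\subset\C$ through the origin there is an $\omega^*$ such that $c_1(\omega^*),c_2(\omega^*)\in\Lambda_0\setminus\{0\}$ and $(c_1,c_2)$ is a local biholomorphism at $\omega^*$.
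\end{lem}

\noindent{\bf Proof}: The functions $c_j$ are holomorphic and homogeneous of degree $-1$. They have no common zero, since otherwise a primitive of $P$ would be an elliptic function with just one simple pole. So $c_2/c_1$ is a holomorphic map from the upper half-plane $\{\im(\omega_2/\omega_1)>0\}$ to the Riemann sphere.

Consider the lattice $\mathbb Z+i\mathbb Z$. On the line $\im z=\frac12$ the function $\wp$ takes values in $[\wp(i/2),0]$. On the line $\re z=\frac12$ it takes values in $[0,\wp(1/2)]$. Integrating along these lines we find:
\begin{itemize}
\item for $\omega=(1,i)$, where $e=\wp(i/2)<0$, that $c_1>0$ and $\im c_2>0$;
\item for $\omega=(1,1+i)$, where $e=0$, that $c_1<0$ and $\im c_2>0$.
\end{itemize}
Thus $\im(c_2/c_1)$ takes both signs. The preimage of $\R\cup\{\infty\}$ then separates the half-plane, and so is uncountable. Choose a point of it that is not a zero, a pole or a critical point of $c_2/c_1$. By homogeneity, $(c_1,c_2)$ is a local biholomorphism at every $\omega$ over this point. Multiplying $\omega$ by a suitable complex number puts $c_1$ and $c_2$ on $\Lambda_0$. \qed

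\begin{thm}[Existence of $H$-tori]\label{main}
The space $\E(\kappa,\tau)$ contains an immersed torus of constant mean curvature $H$ if and only if $4H^2+\kappa>0$ and $(H,\tau)\ne(0,0)$. In that case it contains infinitely many, no two of which cover congruent surfaces.
\end{thm}

\noindent{\bf Proof}: The conditions are necessary by Lemma \ref{nec}. We assume them and use the normalization (\ref{const}).

\medskip
\noindent{\it Step 1: a family of immersions.} Given $\omega$, let $e',e''$ be the values of $\wp$ at the two half-periods other than $\omega_2/2$. Set
$$\delta=(e-e')(e-e'')\ne0,\qquad \gamma=\frac8{k+2},\qquad q=(k+2)\delta,\qquad f_0=iP(0)\ne0 .$$
For $\eps>0$ choose a point of $\mathcal P_2$ at which
$$\varphi=\eps f_0,\qquad \nu=v=0,\qquad Q=\eps^2q,\qquad \Gamma=\gamma/\eps .$$
To do so, take $s_1=s_2=\sqrt{\eps f_0}$ and $w=iu/2$, where $u$ is the value prescribed by Lemma \ref{reduced}, and then solve (\ref{BQ}) for $p$. Consider the orbit through this point at $z=0$.

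Write $\varphi=\eps f$ and $\nu=\eps n$, and put
$$\sigma_\pm=q/f+(k\pm2)f,\qquad \tilde u=\gamma+\eps^2\im\bigl(q/f-(k-2)f\bigr).$$
Then (\ref{red}) becomes
\begin{equation}\label{scaled}
\begin{aligned}
\partial f&=-\tfrac12f\,(v-in\tilde u),&\quad \partial\bar f&=\frac{2\eps^2n|f|^2}{1-\eps^2n^2},\\
\partial n&=-\tfrac14(\sigma_+-\eps^2n^2\sigma_-),& \partial v&=\tfrac i4\tilde u\,\sigma_+-\tfrac{\eps^2}4nv\,\sigma_-+\frac{\eps^2f\bar\sigma_+}{1-\eps^2n^2},
\end{aligned}
\end{equation}
with $(f,n,v)=(f_0,0,0)$ at $z=0$. Along any path in $\C$, this is an ordinary differential equation on the set $\{f\neq0,\ \eps^2n^2<1\}$. It depends smoothly on $(\eps,\omega)$, {\it also across $\eps=0$}. If $\eps>0$ and its solution exists along the whole path, then by uniqueness the orbit has $\varphi\neq0$ there and agrees with that solution.

For $\eps=0$ the system says that $f$ and $V=v-i\gamma n$ are holomorphic, with
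\begin{equation}\label{limit}
f'=-\tfrac12fV,\qquad V'=\tfrac{i\gamma}2\sigma_+=4i\,(f+\delta/f).
\end{equation}
From $P'^2=4P^3+12eP^2+4\delta P$ we get $(P'/P)'=2P-2\delta/P$. Since $P'(0)=0$, the solution is
$$f=iP,\qquad V=-2P'/P,$$
away from the zeros and poles of $P$. The function $V$ has a simple zero at each lattice point, because $\wp''(\omega_1/2)\ne0$.

In particular $\partial n(0)\ne0$, and this value does not depend on $\eps$. Thus $\nu\not\equiv0$, and for every $\eps>0$ the orbit defines an $H$-immersion $X=X_{\eps,\omega}:\C\to\E$. We normalize it by $\hat F(0)=1$.

\medskip
\noindent{\it Step 2: double periodicity.} Fix $\omega^*$, to be chosen in Step 4, and take $(\eps,\omega)$ near $(0,\omega^*)$. For $j=1,2$ fix a path from $0$ to $\omega_j^*$ that avoids the zeros and poles of the function $P$ belonging to $\omega^*$. Extend it by a segment to a variable point $z$ near $\omega^*_j$. The end value $(f,n,v)$ of the solution of (\ref{scaled}) is a smooth function of $(z,\eps,\omega)$.

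Since the zero of $V$ is simple, the implicit function theorem gives a smooth $z_j(\eps,\omega)$ at which $n=v=0$, with $z_j(0,\omega)=\omega_j$.

The system (\ref{scaled}) is invariant under
$$(z,f,n,v)\longmapsto(2z_j-z,\,f,\,-n,\,-v).$$
This symmetry fixes the end point of our solution. Continue the path from $z_j$ to $2z_j$ by its reflected image, and call the whole path $\beta_j$. The solution exists along $\beta_j$ and ends at its initial value $(f_0,0,0)$.

Let $\eps>0$. By uniqueness, $(\varphi,\nu,v)$ takes the same values at $z$ and at $z+2z_j$ for $z$ near $0$. So do the forms (\ref{hat}). Hence $\hat F(z+2z_j)=g_j\hat F(z)$ near $0$, where $g_j=\hat F(2z_j)$. By analyticity,
\begin{equation}\label{equiv}
X(z+2z_j)=g_jX(z)\qquad\text{for all }z\in\C .
\end{equation}
The commutator of $g_1$ and $g_2$ fixes the surface pointwise and preserves the orientation of $\E$. Therefore $g_1g_2=g_2g_1$.

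\medskip
\noindent{\it Step 3: the monodromy.} The element $g_j$ is obtained by integrating (\ref{hat}) along $\beta_j$. These forms are $\eps$ times forms that are smooth in $(\eps,\omega)$. Hence
$$g_j=\exp(\eps Y_j),$$
where $Y_j(\eps,\omega)\in\mathfrak g$ is smooth across $\eps=0$. The value $Y_j(0,\omega)$ is the integral along $\beta_j$ of
$$\Bigl(2i\im(\mu_0f\,dz),\ \ 2\re\bigl[\bigl(i(\mu_0^2+1)f-\tfrac i4\sigma_+\bigr)dz\bigr],\ \ 2\re(\mu_0f\,dz)\Bigr),$$
with $f=iP$. By (\ref{limit}), $\sigma_+dz$ is a multiple of $dV$, so its integral vanishes. As $\mu_0^2+1=2H\mu_0$, we obtain
\begin{equation}\label{Y0}
Y_j(0,\omega)=\mathcal L\bigl(2i\mu_0c_j(\omega)\bigr),\qquad \mathcal L(c)=2\im c\;(i,-2H,0)+2\re c\;\xi .
\end{equation}

For small $\eps>0$, the relation $g_1g_2=g_2g_1$ gives $e^{\eps\operatorname{ad}Y_1}Y_2=Y_2$, since $\exp$ is injective near $0$. The operator $(e^x-1)/x$ is invertible at $x=\eps\operatorname{ad}Y_1$, so
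\begin{equation}\label{comm}
[Y_1,Y_2]=0 .
\end{equation}

\medskip
\noindent{\it Step 4: closing the periods.} On the element $(i,-2H,0)$ the form $a^2+\kappa|b|^2$ takes the value $4H^2+\kappa>0$. By Lemma \ref{rot} i), $\mathcal L$ is a real linear isomorphism from $\C$ onto the span of a unit rotation $R_*$ and $\xi$. Take $\omega^*$ from Lemma \ref{period}, for the line
$$\Lambda_0=\{c:\ \mathcal L(2i\mu_0c)\in\R R_*\}.$$
Then $Y_j(0,\omega^*)=\theta_j^*R_*$ with $\theta_j^*\ne0$.

Let $R=R(Y_1(\eps,\omega))$ be given by Lemma \ref{rot} ii). Fix an inner product on $\mathfrak g$, and let $\theta_jR+h_j\xi$ be the orthogonal projection of $Y_j$ on the span of $R$ and $\xi$. By (\ref{comm}),
$$Y_j=\theta_jR+h_j\xi\qquad\text{for }\eps>0 .$$
The map $\Psi_\eps(\omega)=(\theta_1,h_1,\theta_2,h_2)\in\R^4$ is smooth in $(\eps,\omega)$. For $\eps=0$ we have $R=R_*$, so by (\ref{Y0}) the map $\Psi_0$ is $(c_1,c_2)$ followed by a real linear isomorphism. It is thus a local diffeomorphism at $\omega^*$.

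By the inverse function theorem, for all small $\eps$ the image of $\Psi_\eps$ contains a fixed neighbourhood of $(\theta_1^*,0,\theta_2^*,0)$. So for each small $\eps>0$ we can choose $\omega=\omega(\eps)$, tending to $\omega^*$ as $\eps\to0$, such that
$$h_1=h_2=0,\qquad \eps\theta_1,\ \eps\theta_2\in2\pi\mathbb Q .$$
Then $g_j=\exp(\eps\theta_jR)$, and $g_1^m=g_2^m=1$ for some $m\geq1$. The numbers $z_1,z_2$ are close to $\omega_1^*,\omega_2^*$, hence independent over $\R$. By (\ref{equiv}), $X$ descends to an $H$-immersion of the torus $\C/(2mz_1\mathbb Z+2mz_2\mathbb Z)$.

\medskip
\noindent{\it Step 5: the tori are distinct.} A fixed small disc about $z=0$ has diameter $O(\eps)$ in the induced metric. On it, as $\eps\to0$,
$$|\nabla\nu|=\frac{2|\partial\nu|}{\varrho}\longrightarrow\frac{k+2}4\,\Bigl|1-\frac{\delta}{P^2}\Bigr| ,$$
and the limit is not constant. Hence $\max|\nabla^2\nu|\to\infty$.

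On the other hand, $|\nabla^2\nu|$ is at most a constant times $1+|A|^2+|\nabla A|$, where $A$ is the shape operator. So $\max(|A|^2+|\nabla A|)$ takes infinitely many values on our tori. This number is unchanged by ambient isometries and by coverings. \qed

\begin{coro}
There are immersed $H$-tori in $\hyp^2\times\R$ exactly when $|H|>\frac12$, in ${\rm Nil}_3$ exactly when $H\neq0$, and in $\widetilde{\rm PSL}_2(\R)$ exactly when $|H|>\frac12\sqrt{-\kappa}$. In particular, for $n=2$ and $r=1$, the Alexandrov Theorem of {\rm\cite{HH,ESE}} fails for immersions at every value of $H$ for which a closed $H$-surface exists.
\end{coro}

\section{Generalization: every $H$-torus is of finite type}

We now show that the vector fields of Section 3 produce all the tori. The hypothesis $\nu\not\equiv0$ below only excludes tori made of fibres, which exist only in the Berger spheres.

\begin{thm}\label{finite}
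Every immersed $H$-torus in $\E(\kappa,\tau)$ with $\nu\not\equiv0$ is of finite type. That is, its universal cover is the immersion defined by an orbit in some $\mathcal P_d$, with $Q\ne0$.
\end{thm}

\noindent{\bf Proof}: By Lemma \ref{nec} we may use the normalization (\ref{const}). Write the torus conformally as a quotient of $\C$, and take $s$ from Proposition \ref{rep}. We write $s'=\partial s$.

\medskip
\noindent{\it Step 1: the function $Q=2\det(s,s')$ is a nonzero constant.} The conjugate of (\ref{dirac}) is
$$\bar\partial s=\mathcal Ms,\qquad \mathcal M=\frac14\begin{pmatrix}-k\bar\varphi&-2\bar s_2^2\\ 2\bar s_1^2&k\bar\varphi\end{pmatrix}.$$
As $\mathcal M$ is traceless,
$$\tfrac12\bar\partial Q=\det\bigl(s,(\partial\mathcal M)s\bigr)=\tfrac k4D\varphi+|s_1|^2s_1\,\partial\bar s_1+|s_2|^2s_2\,\partial\bar s_2=0 .$$
The function $Q$ is doubly periodic, so it is constant.

Suppose $Q=0$. Then the map $[s_1:s_2]$ to the Riemann sphere is antiholomorphic. It is a local diffeomorphism, because $k>-2$ gives
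$$2\det(s,\bar\partial s)=|s_1|^4+k|s_1s_2|^2+|s_2|^4>0.$$
Periods act on this map by rotations. So the round metric pulls back to a metric of positive curvature on the torus, which is impossible.

Hence $s,s'$ are a basis of $\C^2$ at every point, and $s''=Us$ for a doubly periodic function $U$.

\medskip
\noindent{\it Step 2: a formal solution of the Lax equation.} We complexify the Lax equation, replacing $\bar b$ by an independent unknown $b^*$. Put
$$\lambda=\mu^2,\qquad L=\lambda-\tfrac k2,\qquad \Pi=\lambda^2-k\lambda+1=L^2+1-\tfrac{k^2}4,\qquad a=i\mu\kappa_\mu h .$$
The equations for $K=(b,b^*,h)$ are
\begin{equation}\label{cx}
\begin{aligned}
\partial b&=-L\varphi b-\Pi s_1^2h,&\quad \bar\partial b&=(\lambda^{-1}-\tfrac k2)\bar\varphi b+\lambda^{-1}\Pi\bar s_2^2h,\\
\partial b^*&=L\varphi b^*-\Pi s_2^2h,& \bar\partial b^*&=-(\lambda^{-1}-\tfrac k2)\bar\varphi b^*+\lambda^{-1}\Pi\bar s_1^2h,\\
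\partial h&=\tfrac12(s_2^2b+s_1^2b^*),& \bar\partial h&=-\tfrac12\lambda^{-1}(\bar s_1^2b+\bar s_2^2b^*).
\end{aligned}
\end{equation}
We abbreviate them as $\partial K=\mathcal UK$ and $\bar\partial K=\mathcal VK$. By Section 2, the operators $\partial-\mathcal U$ and $\bar\partial-\mathcal V$ commute. Both $\mathcal U$ and $\mathcal V$ are skew for the quadratic form $I(K)=bb^*+\Pi h^2$.

Introduce coordinates $\alpha,\beta,\gamma$ by
$$\mathbf K=\begin{pmatrix}b&-Lh\\-Lh&-b^*\end{pmatrix}=\alpha\,ss^T+\tfrac\beta2\bigl(ss'^T+s's^T\bigr)+\gamma\,s's'^T .$$
Then
\begin{equation}\label{I}
I(K)=\tfrac{Q^2}{16}(\beta^2-4\alpha\gamma)+(1-\tfrac{k^2}4)L^{-2}\,\mathbf K_{12}^2 .
\end{equation}
Let $\mathcal N$ be the matrix of the map $x\mapsto\det(s,x)s$. The equation $\partial K=\mathcal UK$ reads
$$\partial\mathbf K=\tfrac L2(\mathcal N\mathbf K+\mathbf K\mathcal N^T)+(1-\tfrac{k^2}4)L^{-1}\mathbf K_{12}\operatorname{diag}(s_1^2,-s_2^2).$$
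Since $\mathcal Ns=0$ and $\mathcal Ns'=\frac Q2s$, its three components are
\begin{equation}\label{rec}
\begin{aligned}
\tfrac14QL\beta&=\partial\alpha+U\beta+L^{-1}l_1,\\
\tfrac12QL\gamma&=2\alpha+\partial\beta+2U\gamma+L^{-1}l_2,\\
0&=\beta+\partial\gamma+L^{-1}l_3 .
\end{aligned}
\end{equation}
Here the $l_i$ are linear forms in $\alpha,\beta,\gamma$ whose coefficients are doubly periodic and independent of $L$.

We look for formal power series $\alpha=\sum\alpha_jL^{-j}$, $\beta=\sum\beta_jL^{-j}$ and $\gamma=\sum\gamma_jL^{-j}$, with $\alpha_0=1$ and $\beta_0=\gamma_0=0$. We impose the first two equations of (\ref{rec}) and the condition $I(K)=-Q/L$.

The two equations express $\beta_{j+1}$ and $\gamma_{j+1}$ through $\alpha_0,\dots,\alpha_j$ and their derivatives. Moreover, $\gamma_{j+1}-4\alpha_j/Q$ involves only $\alpha_0,\dots,\alpha_{j-1}$. In particular $\gamma_1=4/Q$, and the condition on $I$ holds at order $L^{-1}$. For $j\ge1$, the coefficient of $L^{-j-1}$ in (\ref{I}) is $-2Q\alpha_j$ plus terms in $\alpha_0,\dots,\alpha_{j-1}$. So $\alpha_j$ is determined without integration, and all the coefficients are doubly periodic.

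The error $\partial K-\mathcal UK$ corresponds to a matrix $\rho\,s's'^T$, for some formal series $\rho$. Differentiating $I(K)=-Q/L$ gives $\rho\,\bigl(Q^2/4+O(L^{-1})\bigr)=0$. Thus $\partial K=\mathcal UK$.

Next, $\tilde K=\bar\partial K-\mathcal VK$ also satisfies (\ref{rec}), and it is orthogonal to $K$ for $I$. Suppose $\tilde K\ne0$, and let $L^j$ be the highest power that occurs in its coordinates $\tilde\alpha,\tilde\beta,\tilde\gamma$. By (\ref{rec}) we have
$$\tilde\alpha=tL^j+\dots,\qquad \tilde\beta=O(L^{j-1}),\qquad \tilde\gamma=(4t/Q)L^{j-1}+\dots,$$
with $t\not\equiv0$. By (\ref{I}), the product of $K$ and $\tilde K$ then has leading term $-QtL^{j-1}$, a contradiction. So $K$ solves (\ref{cx}).

\medskip
\noindent{\it Step 3: a polynomial solution.} Expand $K$ in powers of $\lambda$, as $K=\sum_{j\le0}(b_j,b_j^*,h_j)\lambda^j$. The leading terms of $b$, $b^*$ and $h$ are $s_1^2$, $-s_2^2$ and $-\varphi\lambda^{-1}$. Consider
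$$\mathbf w_j=(b_j,\,b_j^*,\,h_j,\,h_{j-1},\ b_{j-1},\,b^*_{j-1},\,h_{j-2}).$$
The equations (\ref{cx}) express $\partial$ of the first four entries, and $\bar\partial$ of the last three, linearly in terms of $\mathbf w_j$. The coefficients do not depend on $j$. Thus all the $\mathbf w_j$ solve one linear elliptic system, on a flat vector bundle over the torus, and so they span a finite-dimensional space.

It follows that $\sum_{i=2}^m t_i\mathbf w_{-i}=0$ for some $m\geq2$ and constants $t_i$ with $t_m=1$. The series $(\sum t_i\lambda^i)K$ solves (\ref{cx}), and its vector $\mathbf w_0$ vanishes. Split it as $K_++K_-$, where $K_+$ contains the positive powers of $\lambda$. In $K_-$, the entries $b,b^*$ are $O(\lambda^{-2})$ and $h$ is $O(\lambda^{-3})$. When we substitute into (\ref{cx}), $K_+$ produces only nonnegative powers of $\lambda$ and $K_-$ only negative ones. Hence $K_+$ is itself a solution.

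Let $(b,b^*,a)$ be the Laurent polynomials in $\mu$ given by $K_+$. They contain only positive powers of $\mu$, and their leading terms are
$$\mu^{2m}s_1^2,\qquad -\mu^{2m}s_2^2,\qquad i\mu^{2m+1}\varphi .$$
For $|\mu|=1$ the triple $(\overline{b^*},\bar b,\bar a)$ is another solution of the complexified Lax equation. So the pair $(b+\overline{b^*},\,a+\bar a)$ is a real solution, and it has the form (\ref{poly}) with $d=2m$.

Together with $s$, this pair defines a map $\C\to\mathcal P_d$ that satisfies (\ref{lax}) with $\partial$ in place of $Z$. Since $Q\ne0$, the set $s_1s_2\ne0$ is dense, and there these equations determine the derivatives of all the coordinates. Therefore the map is an orbit. \qed

\end{document}
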